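\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dist}{\operatorname{dist}}

\title{Gap theorems for subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the automorphism group of a transitive subshift of
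subquadratic complexity is locally finite modulo the shift. This
settles the Burnside problem left open by Cyr--Kra and
Pavlov--Schmieding, and determines which groups occur. Without
transitivity, every finitely generated group of automorphisms is
virtually abelian. Both statements fail at quadratic complexity.
We also show that if $p$ is the complexity function of a subshift
or an infinite word, then a finite limit of $p(n)/n$ is an integer,
and we find the optimal order in Cassaigne's bound on $p(n+1)-p(n)$.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}
\label{sec0}

Let $\Al$ be a finite alphabet. A \emph{subshift} is a nonempty closed
subset $X$ of $\Al^{\ZZ}$ with $\sigma X=X$, where
$(\sigma x)_i=x_{i+1}$. Its \emph{complexity} $p(n)$ is the number of
words of length $n$ that occur in points of $X$. Its \emph{automorphism
group} $\Aut(X)$ consists of the homeomorphisms of $X$ commuting with
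$\sigma$. We call $X$ \emph{transitive} if some orbit is dense,
\emph{minimal} if all orbits are dense, and \emph{subquadratic} if
\begin{equation}
\label{E0.0.1}\tag{E0.0.1}
\liminf_{n\to\infty}\frac{p(n)}{n^2}=0 .
\end{equation}

Slow growth of $p$ restricts $\Aut(X)$. If $X$ is minimal and
$p(n)=O(n)$, then $\Aut(X)/\langle\sigma\rangle$ is finite
\cite{CQY16, CK15, DDMP16}. For any $X$ with $p(n)=O(n)$, the finitely
generated subgroups of $\Aut(X)$ are virtually abelian \cite{CK15}.
Cyr and Kra \cite{CK16} proved that $\Aut(X)/\langle\sigma\rangle$ is a
torsion group when $X$ is transitive and subquadratic. Their theorem
leaves a problem of Burnside type: must this group be locally finite,
or can it contain, for instance, the Grigorchuk group?

The best result that we know of is due to Pavlov and Schmieding
\cite{PS23}, who proved local finiteness for transitive $X$ with
\[
\liminf_{n\to\infty}\frac{\log (p(n)/n)}{\log\log\log n}=0 .
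\]
They obtained it under weaker bounds conditionally on Grigorchuk's Gap
Conjecture. They also showed that $\Aut(X)$ is amenable whenever
$p(n)=o(n^2/\log n)$, improving \cite{CK20}. Our main result covers the
whole subquadratic range, unconditionally.

\begin{theorem}
\label{thm0.1}
Let $X$ be a subquadratic subshift.
\begin{enumerate}
\item[(1)]
If $X$ is transitive, then $\Aut(X)/\langle\sigma\rangle$ is locally
finite.
\item[(2)]
In general, every finitely generated subgroup of $\Aut(X)$ is
virtually abelian. In particular, $\Aut(X)$ is amenable.
\end{enumerate}
\end{theorem}

The method of \cite{PS23} is to count automorphisms of bounded range
and then to appeal to results on the growth of groups. We use instead
the idea behind the extension of Bergman's gap theorem
\cite[Theorem 2.5]{KL00} to nonsymmetric operads by Qi, Xu, Zhang and
Zhao \cite[Lemmas 4.8 and 4.9]{QXZZ20}. A tree monomial with two long
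branches has quadratically many submonomials, so below quadratic growth
every branch off the main one is short. Our monomials are the functions
$\sigma^i g f$, where $f$ reads one letter and $g$ is a word in finitely
many automorphisms. The power of $\sigma$ is the main branch and $g$ is
the side branch. Shortness of the side branch gives a finite
dimensional representation over $\QQ(t)$, where $t$ acts as the shift.
This reduces the question to the Burnside problem for linear groups.

Both parts of Theorem \ref{thm0.1} fail for subshifts with
$p(n)=(n+1)^2$, apart from the assertion about amenability; see
Examples \ref{ex3.4} and \ref{ex3.5}. Together with the constructions
in \cite{DDMP16, PS23}, the theorem gives a classification.

\begin{theorem}
\label{thm0.2}
A group is isomorphic to $\Aut(X)/\langle\sigma\rangle$ for some
transitive subquadratic subshift $X$ if and only if it is countable and
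locally finite. In this case $X$ can be taken to be minimal.
\end{theorem}

The second half of the paper concerns gaps for $p$ itself. Here we also
allow one-sided infinite words, whose complexity is defined in the same
way. The Morse--Hedlund theorem \cite{MH38} shows that $p(n)/n$ cannot
converge to a number in $(0,1)$, and Heinis \cite{Hei02} excluded the
interval $(1,2)$. As far as we know, it has remained open whether the
limit must always be an integer; see \cite{CN10} for a survey.

\begin{theorem}
\label{thm0.3}
Let $p$ be the complexity of a subshift or of an infinite word. Put
$\alpha=\liminf p(n)/n$ and $\beta=\limsup p(n)/n$, and suppose that
$\beta<\infty$.
\begin{enumerate}
\item[(1)]
If $\alpha=\beta$, then $\alpha$ is an integer.
\item[(2)]
If $\beta\geq 1$, then
$\dist([\alpha,\beta],\ZZ)\leq 150\,\beta\log_2(38\beta)\,(\beta-\alpha)$.
\end{enumerate}
\end{theorem}

This follows from an estimate for $s(n):=p(n+1)-p(n)$ that holds at
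every rate of growth.

\begin{theorem}
\label{thm0.4}
Let $X$ be a subshift, let $n\geq 3$ and put $a=p(3n)/n$. Then
\[
s(n)+\sum_{j=n}^{2n-1}|s(j+1)-s(j)|\leq 12\,a\log_2(6a+2).
\]
The same holds for an infinite word, with $a=p(3n)/n+3$.
\end{theorem}

Cassaigne \cite{Cas96} proved that if $p(n)\leq cn$ for all $n$, then
$s$ is bounded by a quantity of order $c^3$. Theorem \ref{thm0.4}
lowers this to $c\log c$. For $d>1$ it shows that $p(n)=O(n^d)$ implies
$s(n)=O(n^{d-1}\log n)$. Neither logarithm can be removed
[Proposition \ref{pro6.2}]. The proof of Theorem \ref{thm0.4} combines
the periodicity argument of Bergman's theorem with a counting method
that Kempa and Kociumaka \cite{KK20} introduced for the
Burrows--Wheeler transform of a finite string.

The subshift in Example \ref{ex3.5} is not minimal, and our methods do
not answer the following question.

\begin{question}
\label{que0.5}
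Let $X$ be a minimal subshift with $p(n)=O(n^2)$. Is every finitely
generated subgroup of $\Aut(X)$ virtually abelian?
\end{question}

Section \ref{sec1} fixes notation and states two results that we
quote. In Section \ref{sec2} we construct the representation and study
its kernel. Theorems \ref{thm0.1} and \ref{thm0.2} are proved in
Section \ref{sec3}, Theorem \ref{thm0.4} in Section \ref{sec4}, and
Theorem \ref{thm0.3} in Section \ref{sec5}. Section \ref{sec6} treats
the sharpness of Theorem \ref{thm0.4}.

\section{Preliminaries}
\label{sec1}

\subsection{Words and automorphisms}
Let $\LL_n$ be the set of words of length $n$ occurring in $X$, and
let $\LL=\bigcup_n\LL_n$. Every word of $\LL$ can be extended within
$\LL$ on both sides. Hence $p$ is nondecreasing, and
\begin{equation}
\label{E1.0.1}\tag{E1.0.1}
s(n)=\sum_{w\in\LL_n}\delta(w),\qquad\text{where}\quad
\delta(w):=|\{b\in\Al: wb\in\LL\}|-1\geq 0 .
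\end{equation}
Formula \eqref{E1.0.1} also holds for an infinite word.

An automorphism $g$ has \emph{range at most $r$} if $(gx)_0$ depends
only on $x_{-r},\dots,x_r$. By compactness every automorphism has
finite range, so $\Aut(X)$ is countable. A product of $j$
automorphisms of range at most $r$ has range at most $jr$.

Since $p$ is nondecreasing, \eqref{E0.0.1} has the following
consequence. For every integer $r\geq 0$ there is an $n\geq 1$ with
\begin{equation}
\label{E1.0.2}\tag{E1.0.2}
p((2r+1)n)\leq n^2/16 .
\end{equation}

\subsection{Two known theorems}
The first is the classical theorem of Burnside and Schur \cite{Sch11}.

\begin{theorem}
\label{thm1.1}
Every finitely generated torsion subgroup of $\GL_m(\mathbb C)$ is
finite.
\end{theorem}

The second is due to Quas and Zamboni \cite{QZ04}. We state it in the
form used in \cite{CK16}.

\begin{theorem}
\label{thm1.2}
For every $n\geq 1$ there is a finite set
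$F\subseteq\ZZ^2\setminus\{0\}$ with the following property. If at most
$n^2/16$ distinct $n\times n$ blocks occur in $\eta:\ZZ^2\to\Al$, then
$\eta$ is invariant under translation by some vector of $F$.
\end{theorem}

\section{The module of locally constant functions}
\label{sec2}

Let $C(X)$ be the space of locally constant functions $X\to\QQ$. The
functions that depend only on the coordinates in a given interval of
length $m$ form a subspace of dimension $p(m)$. For $b\in\Al$, let
$\chi_b$ be the indicator function of $\{x\in X: x_0=b\}$.

The ring $\Lambda=\QQ[t,t^{-1}]$ acts on $C(X)$ by $tf=f\circ\sigma$.
The group $\Aut(X)$ acts by $gf=f\circ g^{-1}$, and the two actions
commute. Put $\KK=\QQ(t)$. Then $\Aut(X)$ acts $\KK$-linearly on
$\KK\otimes_\Lambda C(X)$. Laurent polynomials were used in a related
way by Kari and Szabados \cite{KS20} in their work on Nivat's
conjecture.

\begin{definition}
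\label{def2.1}
For a subgroup $G$ of $\Aut(X)$, let $W_G$ be the $\KK$-subspace of
$\KK\otimes_\Lambda C(X)$ spanned by the elements $1\otimes g\chi_b$
with $g\in G$ and $b\in\Al$. Let $\rho_G:G\to\GL(W_G)$ be the resulting
representation.
\end{definition}

The next lemma is our version of the statement that side branches are
short.

\begin{lemma}
\label{lem2.2}
If $X$ is subquadratic and $G$ is finitely generated, then $W_G$ is
finite dimensional over $\KK$.
\end{lemma}

\begin{proof}
Let $S$ be a finite generating set of $G$ with $1\in S=S^{-1}$, and let
$r$ bound the ranges of its elements. Choose $n$ as in \eqref{E1.0.2}.
We show that $\dim_\KK W_G<n$.

Let $W_j$ be the span of the elements $1\otimes g\chi_b$ with
$g\in S^j$ and $b\in\Al$. Then $W_{j+1}=\sum_{g\in S}gW_j$. So the chain
$0\subseteq W_0\subseteq W_1\subseteq\cdots$ increases strictly until
it reaches $W_G$.

Suppose that $\dim_\KK W_G\geq n$. Then $\dim_\KK W_{n-1}\geq n$, so
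there are functions $f_1,\dots,f_n$ of the form $g\chi_b$, with
$g\in S^{n-1}$, that are linearly independent over $\Lambda$. Hence the
$n^2$ functions
\[
t^if_j,\qquad 0\leq i\leq n-1,\quad 1\leq j\leq n,
\]
are linearly independent over $\QQ$. They depend only on the
coordinates from $-r(n-1)$ to $(r+1)(n-1)$, and there are at most
$(2r+1)n$ such coordinates. Thus $n^2\leq p((2r+1)n)$, contradicting
\eqref{E1.0.2}.
\end{proof}

The representation $\rho_G$ need not be faithful, because $C(X)$ may
have $\Lambda$-torsion. The next two lemmas deal with this. They hold
for every subshift.

\begin{lemma}
\label{lem2.3}
If $f\in C(X)$ is annihilated by a nonzero element of $\Lambda$, then
$t^qf=f$ for some $q\geq 1$.
\end{lemma}

\begin{proof}
The space $\Lambda f$ is finite dimensional over $\QQ$, so its elements
are determined by their values on some finite subset of $X$. Each
$t^if$ takes its values in the finite set $f(X)$. Hence only finitely
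many of the functions $t^if$ are distinct. The assertion follows
because $t$ is invertible.
\end{proof}

\begin{lemma}
\label{lem2.4}
The kernel of $\rho_G$ is locally finite.
\end{lemma}

\begin{proof}
Let $H$ be generated by $h_1,\dots,h_k\in\ker\rho_G$. Each function
$h_j\chi_b-\chi_b$ is a torsion element of $C(X)$. By Lemma
\ref{lem2.3}, there is a $q\geq1$ such that $t^q-1$ annihilates all of
them. In other words, every $h_j$ fixes every function $(t^q-1)\chi_b$.
So $H$ fixes these functions, that is,
\begin{equation}
\label{E2.4.1}\tag{E2.4.1}
\chi_b(\sigma^{i+q}hx)-\chi_b(\sigma^{i}hx)
=\chi_b(\sigma^{i+q}x)-\chi_b(\sigma^{i}x)
\end{equation}
for all $h\in H$, $x\in X$, $b\in\Al$ and $i\in\ZZ$.

Fix $x$. By \eqref{E2.4.1}, each of the letters $(hx)_i$ and
$(hx)_{i+q}$ determines the other, in a way that does not depend on
$h$. Hence $hx$ is determined by $(hx)_0\cdots(hx)_{q-1}$, and the
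orbit $Hx$ has at most $p(q)$ points.

Thus all point stabilizers in $H$ have index at most $p(q)$. A finitely
generated group has only finitely many subgroups of a given index, so
the intersection of the stabilizers has finite index. This intersection
is trivial, and therefore $H$ is finite.
\end{proof}

\section{The gap theorem for automorphism groups}
\label{sec3}

\subsection{Orbit-preserving automorphisms}
Define
\[
N(X):=\{g\in\Aut(X): gx\in\{\sigma^ix:i\in\ZZ\}\text{ for all }x\in X\}.
\]

\begin{lemma}
\label{lem3.1}
$N(X)$ is an abelian normal subgroup of $\Aut(X)$. If $X$ is
transitive, then $N(X)=\langle\sigma\rangle$.
\end{lemma}

\begin{proof}
It is the kernel of the action of $\Aut(X)$ on the set of
$\sigma$-orbits. If $gx=\sigma^ix$ and $hx=\sigma^jx$, then
$ghx=\sigma^{i+j}x=hgx$. If $gx=\sigma^ix$ and the orbit of $x$ is
dense, then $g$ and $\sigma^i$ agree on a dense set.
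\end{proof}

For transitive $X$ the next lemma is the theorem of Cyr and Kra
\cite{CK16}, and we follow their argument.

\begin{lemma}
\label{lem3.2}
If $X$ is subquadratic, then $\Aut(X)/N(X)$ is a torsion group.
\end{lemma}

\begin{proof}
Let $g$ have range at most $r$. Choose $n$ as in \eqref{E1.0.2} and $F$
as in Theorem \ref{thm1.2}. For $x\in X$ put $\eta_x(i,j)=(g^jx)_i$. An
$n\times n$ block of $\eta_x$ whose lowest row is $j$ is determined by
a word of length $n+2r(n-1)$ in $g^jx$. So there are at most $n^2/16$
such blocks, and $\sigma^kg^lx=x$ for some $(k,l)\in F$.

Let $P$ be the set of points fixed by $\sigma^k$ for some $(k,0)\in F$.
It is finite and is permuted by $g$. Let $e\geq 1$ be a multiple of the
order of this permutation and of all nonzero second coordinates of
vectors in $F$. If $x\in P$, then $g^ex=x$. Otherwise $l\neq0$ and
$g^ex=\sigma^{-ke/l}x$. Hence $g^e\in N(X)$.
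\end{proof}

We can now prove a statement that contains Theorem \ref{thm0.1}.

\begin{theorem}
\label{thm3.3}
If $X$ is subquadratic, then $\Aut(X)/N(X)$ is locally finite.
\end{theorem}

\begin{proof}
Let $G$ be a finitely generated subgroup of $\Aut(X)$. Write
$N=G\cap N(X)$, $\rho=\rho_G$ and $U=\ker\rho$. By Lemma \ref{lem3.2},
$G/N$ is a torsion group. We must show that it is finite.

Let $E$ be the centralizer of $\rho(N)$ in $\End_\KK(W_G)$. It is
finite dimensional by Lemma \ref{lem2.2}, and it contains $\rho(N)$
because $N$ is abelian. As $N$ is normal, $G$ acts linearly on $E$ by
conjugation, and $N$ acts trivially. So the image of $G$ in $\GL(E)$ is
a finitely generated torsion group. The field $\KK$ embeds in
$\mathbb C$, so this image is finite by Theorem \ref{thm1.1}.

Let $G_1$ be the kernel of the action on $E$. It has finite index in
$G$, hence is finitely generated, and it contains $U$ and $N$. The
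group $\rho(G_1)$ centralizes $E$. In particular it centralizes
$\rho(N)$, so it lies in $E$. Therefore $\rho(G_1)\cong G_1/U$ is
abelian. It follows that $G_1/UN$ is a finitely generated abelian
torsion group, and thus is finite.

Consequently $UN$ has finite index in $G$ and is finitely generated.
The group $UN/N\cong U/(U\cap N)$ is then finitely generated, and it is
locally finite by Lemma \ref{lem2.4}. So it is finite, and so is $G/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.1}]
Combine Theorem \ref{thm3.3} with Lemma \ref{lem3.1}. A directed union
of virtually abelian groups is amenable.
\end{proof}

\subsection{Realization and sharpness}

\begin{proof}[Proof of Theorem \ref{thm0.2}]
The condition is necessary by Theorem \ref{thm0.1}(1) and the
countability of $\Aut(X)$. Sufficiency is known. By \cite{DDMP16},
every finite group is isomorphic to $\Aut(X)/\langle\sigma\rangle$ for
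a minimal substitution subshift $X$, and such a subshift is
subquadratic. By \cite{PS23}, for every countably infinite locally
finite group $\Gamma$ and every unbounded increasing function $f$,
there is a minimal subshift with
$\Aut(X)/\langle\sigma\rangle\cong\Gamma$ and $p(n)=o(nf(n))$. Take
$f(n)=n$.
\end{proof}

Two known examples show that \eqref{E0.0.1} cannot be weakened to
$p(n)=O(n^2)$. Recall that a Sturmian subshift is minimal and has
complexity $n+1$.

\begin{example}
\label{ex3.4}
Let $Y$ and $Y'$ be Sturmian subshifts whose slopes, together with $1$,
are linearly independent over $\QQ$. Then $X=Y\times Y'$ is minimal and
has complexity $(n+1)^2$; see \cite{DDMP16}. The automorphism
$\sigma\times\mathrm{id}$ has infinite order modulo the shift of $X$.
\end{example}

\begin{example}
\label{ex3.5}
This construction is due to Salo and Schraudner. Let $Y$ be Sturmian,
and let $Z\subseteq\{0,1\}^\ZZ$ consist of the sequences with at most
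one letter $1$. Then $X=Y\times Z$ has complexity $(n+1)^2$. The
topological full group of $Y$ consists of the homeomorphisms
$\gamma(y)=\sigma^{c(y)}y$ with $c:Y\to\ZZ$ continuous. Let $\gamma$
act on $(y,z)$ by keeping $y$ and moving the letter $1$ of $z$, if there
is one, from its position $i$ to $i+c(\sigma^iy)$. This embeds the
topological full group in $\Aut(X)$. By Matui \cite{Mat06}, its
commutator subgroup is infinite, simple and finitely generated, and so
is not virtually abelian.
\end{example}

\section{Differences of the complexity function}
\label{sec4}

In this section $X$ is any subshift. We fix $n\geq3$ and put
\[
h=\lfloor n/3\rfloor,\qquad a=p(3n)/n,\qquad \lambda=\log_2(6a+2).
\]
Note that $h+1>n/3$, $n-h\geq 2h$ and $2n+1+h\leq 3n$.

\subsection{Periodic words and light words}
A word $v=v_1\cdots v_\ell$ is called \emph{periodic} if there is a $q$
with $1\leq q\leq h$ such that $v_i=v_{i+q}$ for $1\leq i\leq\ell-q$.
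A prefix of a periodic word is periodic. For $v\in\LL$ with
$|v|\leq n+1$, let $e(v)\geq 1$ be the number of words in $\LL_{n+1}$
that begin with $v$.

Part (2) of the next lemma is the alternative on which Bergman's
theorem rests: the windows around a word are distinct, or the word is
periodic. Compare \cite[Lemmas 4.4 and 4.5]{QXZZ20}.

\begin{lemma}
\label{lem4.1}
Let $v\in\LL$ with $n-h\leq|v|\leq n$.
\begin{enumerate}
\item[(1)]
There is at most one letter $b$ such that $vb$ is periodic.
\item[(2)]
If $v$ is not periodic, then $e(v)\leq 3a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\ell=|v|$, and let $vb$ and $vb'$ have periods $q,q'\leq h$.
Since $\ell\geq q+q'$, we have
$b=v_{\ell+1-q}=v_{\ell+1-q-q'}=v_{\ell+1-q'}=b'$.

(2) For each $u\in\LL_{n+1}$ beginning with $v$ and each
$0\leq i\leq h$, extend $u$ within $\LL$ by $i$ letters on the left and
$h-i$ letters on the right. Suppose that $(u,i)$ and $(u',i')$ give the
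same word. If $i\neq i'$, then $v$ has period $|i-i'|\leq h$, which is
excluded. So $i=i'$ and $u=u'$. Therefore
$(h+1)e(v)\leq p(n+1+h)\leq an$.
\end{proof}

\begin{definition}
\label{def4.2}
For each $v\in\LL$ with $n-h\leq|v|\leq n$ we choose one
\emph{preferred} letter $b$ with $vb\in\LL$. If $v$ is periodic, we
choose $b$ so that $vb$ is periodic when this is possible, and
arbitrarily otherwise. If $v$ is not periodic, we choose $b$ so that
$e(vb)$ is maximal. A word $vb\in\LL$ is \emph{light} if
$n-h\leq |v|\leq n$ and $b$ is not the preferred letter of $v$.
\end{definition}

\begin{lemma}
\label{lem4.3}
A word in $\LL_{n+1}$ has at most $\lambda$ light prefixes.
\end{lemma}

\begin{proof}
Let $vb$ be a light prefix. If $v$ is periodic, then $vb$ is not, by
Lemma \ref{lem4.1}(1). So this case occurs at most once. If $v$ is not
periodic, then $e(vb)\leq e(v)/2$. The function $e$ does not increase
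along the prefixes. So if the second case occurs $j\geq1$ times, then
$2^j\leq 3a$ by Lemma \ref{lem4.1}(2). The total is at most
$\log_2\max\{2,6a\}\leq\lambda$.
\end{proof}

\subsection{Breaks}
Write each $z\in\LL_{2n+1}$ as $z=z^-b$ with $b\in\Al$. Order
$\LL_{2n+1}$ by comparing the words $z^-$ lexicographically from right
to left, and settle ties by the letter $b$. The \emph{depth} of a pair
$z,z'$ is the length of the longest common suffix of $z^-$ and $z'^-$.

A \emph{break} is a pair of words that are adjacent in this order, have
depth at least $n$, and end in different letters. Let $B_j$ be the
number of breaks of depth $j$, and let $B=\sum_{j=n}^{2n}B_j$. The next
lemma adapts to subshifts the estimate for irreducible
longest-common-prefix values in \cite{KK20}.

\begin{lemma}
\label{lem4.4}
$B\leq 6a\lambda$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of pairs $(z,k)$ with $z\in\LL_{2n+1}$ and
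$n-h\leq k\leq n$ such that the suffix of $z$ of length $k+1$ is light.

Let $z,z'$ be a break and $n-h\leq k\leq n$. The suffixes of $z$ and
$z'$ of length $k+1$ have the form $vb$ and $vb'$ with $b\neq b'$. At
least one of them is light. Each word belongs to at most two breaks, so
$(h+1)B\leq 2|\Omega|$.

Given $(z,k)\in\Omega$, extend $z$ by $n-k$ letters on the right and
$h-n+k$ letters on the left to a word $y\in\LL_{2n+1+h}$. The pair
$(y,k)$ determines $(z,k)$. The word formed by the last $n+1$ letters of
$y$ has a light prefix of length $k+1$. By Lemma \ref{lem4.3}, each $y$
arises for at most $\lambda$ values of $k$. Hence
$|\Omega|\leq\lambda\, p(3n)=\lambda an$, and the assertion follows from
$h+1>n/3$.
\end{proof}

The function $s$ can decrease only at breaks.

\begin{lemma}
\label{lem4.5}
We have $s(2n)=B_{2n}$, and $s(j)-s(j+1)\leq B_j$ for $n\leq j<2n$.
\end{lemma}

\begin{proof}
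For $w\in\LL$ with $|w|\leq 2n$, let $I(w)$ be the set of
$z\in\LL_{2n+1}$ such that $z^-$ ends with $w$. This is a nonempty
interval of the order. Since words can be extended to the left, the
words of $I(w)$ have exactly $\delta(w)+1$ distinct last letters. If
$|w|=2n$, then $I(w)$ has $\delta(w)+1$ elements and contains
$\delta(w)$ breaks. By \eqref{E1.0.1}, $s(2n)=B_{2n}$.

Let $|w|=j$ with $n\leq j<2n$. Then $I(w)$ is the union of the
consecutive intervals $I(bw)$ with $b\in\Al$ and $bw\in\LL$. Let $B(w)$
be the number of breaks that join two of these intervals. They are
exactly the breaks of depth $j$ inside $I(w)$.

Go through the intervals $I(bw)$ in order. The first one contributes
$\delta(bw)+1$ last letters. A later one contributes at most
$\delta(bw)+1$ new last letters. It contributes at most $\delta(bw)$ if
it is not joined to its predecessor by a break, because the two then
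share a last letter. Therefore
\[
\delta(w)\leq B(w)+\sum_{bw\in\LL_{j+1}}\delta(bw).
\]
Summing over $w\in\LL_j$ gives $s(j)\leq B_j+s(j+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.4}]
For real $x$ we have $|x|=x+2\max\{-x,0\}$. By Lemma \ref{lem4.5},
\[
\sum_{j=n}^{2n-1}|s(j+1)-s(j)|
\leq s(2n)-s(n)+2\sum_{j=n}^{2n-1}B_j\leq 2B-s(n).
\]
The statement for subshifts follows from Lemma \ref{lem4.4}.

Let $u$ be an infinite word and $\#$ a new letter. Let $X$ be the orbit
closure of $\cdots\#\#\#u$. Its words of length $j\geq1$ are those of
$u$, together with the $j$ words that consist of $\#^i$ followed by a
prefix of $u$, where $1\leq i\leq j$. So $X$ has complexity $p(j)+j$ and
difference $s(j)+1$. Apply the first statement to $X$.
\end{proof}

\section{Linear complexity}
\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm0.3}]
If $\beta<1$, then $p$ is bounded by the Morse--Hedlund theorem, and
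$\alpha=\beta=0$. So it suffices to prove (2).

Let $\beta\geq 1$ and $M=75\beta\log_2(38\beta)$. The number $a$ in
Theorem \ref{thm0.4} is at most $6\beta+o(1)$ as $n\to\infty$. Hence
$12a\log_2(6a+2)+1\leq M$ for all large $n$. Since $s$ takes integer
values, the sequence $s(n),\dots,s(2n-1)$ splits into at most $M$
constant blocks. So there are integers $i$, $\ell$ and $k$ with
\[
n\leq i\leq 2n,\qquad \ell\geq n/M,\qquad p(i+\ell)-p(i)=k\ell .
\]

Let $\varepsilon>0$, and take $n$ so large that
$(\alpha-\varepsilon)j\leq p(j)\leq(\beta+\varepsilon)j$ for all
$j\geq n$. As $i/\ell\leq 2M$, we obtain
\[
\alpha-\varepsilon-2M(\beta-\alpha+2\varepsilon)\leq k\leq
\beta+\varepsilon+2M(\beta-\alpha+2\varepsilon).
\]
Letting $\varepsilon\to0$ gives
$\dist([\alpha,\beta],\ZZ)\leq 2M(\beta-\alpha)$.
\end{proof}

Every positive integer $k$ occurs as a limit, since the Arnoux--Rauzy
words on $k+1$ letters have complexity $kn+1$; see \cite{CN10}. For
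algebras, Theorem \ref{thm0.3} gives infinitely many gaps just above
Bergman's.

\begin{corollary}
\label{cor5.1}
Let $A=\bigoplus_{n\geq 0}A_n$ be a semiprime monomial algebra with
finitely many generators, all of degree one. If
$n^{-2}\sum_{j\leq n}\dim A_j$ converges to $c<\infty$, then $2c$ is an
integer.
\end{corollary}

\begin{proof}
We may assume that $A_1\neq0$. For every nonzero word $w$ there is a
word $v$ with $wvw\neq0$. So the nonzero words can be extended on both
sides, and they form the language of a subshift with $p(n)=\dim A_n$.
Since $p$ is nondecreasing, $p(n)$ lies between the averages of $p$ over
$[(1-\varepsilon)n,n]$ and $[n,(1+\varepsilon)n]$. These averages are
$(2-\varepsilon)cn+o(n)$ and $(2+\varepsilon)cn+o(n)$. Hence
$p(n)/n\to 2c$, and Theorem \ref{thm0.3}(1) applies.
\end{proof}

Extendability on one side only is not sufficient.

\begin{example}
\label{ex5.2}
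Let $J$ be an infinite set of natural numbers of density $\theta$. Let
$A$ be the monomial algebra whose nonzero words are the factors of the
infinite words $yx^jyxxx\cdots$ with $j\in J$. Then
$\dim A_n=n+1+|J\cap[0,n-2]|$, so $2c=1+\theta$.
\end{example}

\section{Comments on the logarithm}
\label{sec6}

We finish by showing that the bound in Theorem \ref{thm0.4} has the
right order, even for the single term $s(n)$.

\begin{construction}
\label{con6.1}
For $m\geq2$, let $D_m$ be the concatenation of the words $3x3x$ over
all $x\in\{1,2\}^m$, in any order. A factor of $D_m$ of length
$k\leq m$ contains at most one letter $3$, and $|D_m|=2(m+1)2^m$. So,
for every $k$, the word $D_m$ has at most $2(k+1)2^{\min\{k,m\}}$
factors of length $k$.

Let $\tau_g$ be the substitution $b\mapsto b0^{g-1}$. Given integers
$m_i\geq 2$ and $g_i\geq 1$, put
\[
u=u_1u_2u_3\cdots,\qquad u_i=\tau_{g_i}(D_{m_i}).
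\]
We require that $g_{i+1}\geq|u_1\cdots u_i|$ for all $i$. We claim that
\begin{align}
\label{E6.1.1}\tag{E6.1.1}
p(n)&\leq 5n+8n\,2^{\min\{m_i,\;2+n/g_i\}}
\qquad\text{for } g_i<n\leq g_{i+1},\\
\label{E6.1.2}\tag{E6.1.2}
s(m_ig_i)&\geq m_i2^{m_i-1}.
\end{align}

Write $m=m_i$ and $g=g_i$. Fewer than $n$ windows of length $n$ start
before $u_i$, and fewer than $n$ start in $u_i$ and end after it. A
window starting after $u_i$ contains at most one nonzero letter, which
leaves at most $3n+1$ words. A window inside $u_i$ is determined by its
starting position modulo $g$ and by a factor of $D_m$. The length $k$
of this factor depends only on that residue, and $k\leq 2+n/g$. Since
$g(k+1)\leq4n$, this proves \eqref{E6.1.1}.

There are $m2^{m-1}$ words $v3v'$ with $v,v'$ over $\{1,2\}$ and
$|v|+|v'|=m-1$. For $b\in\{1,2\}$, the word $v3v'b$ occurs in $x3x$,
where $x=v'bv$. So $\tau_g(v3v')$ is followed in $u$ both by $1$ and by
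$2$. Now \eqref{E6.1.2} follows from \eqref{E1.0.1}.
\end{construction}

\begin{proposition}
\label{pro6.2}
The following infinite words exist over a four-letter alphabet.
\begin{enumerate}
\item[(1)]
For every $m\geq2$, a word with $p(n)\leq 13\cdot2^mn$ for all
$n\geq 1$ and $s(n)\geq m2^{m-1}$ for infinitely many $n$.
\item[(2)]
For every real $d>1$, a word with $p(n)=O(n^d)$ and
$\limsup s(n)/(n^{d-1}\log n)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $g_1=1$ and $m_i=m$ for all $i$ in Construction \ref{con6.1}.

(2) Put $g_i=\lceil 2^{m_i/(d-1)}/m_i\rceil$. Let $m_i$ grow fast enough
that the requirement of Construction \ref{con6.1} holds and that
$2^{m_i}m_i^{1-d}\geq 2$ for all $i$.

Let $g_i<n\leq g_{i+1}$, and write $m=m_i$ and $\theta=n/g_i>1$. Then
$n^{d-1}\geq 2^m(\theta/m)^{d-1}$. The function
$\theta\mapsto 2^\theta\theta^{1-d}$ is convex, so on $[1,m]$ it is at
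most $2^mm^{1-d}$. It follows that $2^{\min\{m,\theta\}}\leq n^{d-1}$.
By \eqref{E6.1.1}, $p(n)\leq 5n+32n^d$. Finally,
$m_ig_i\sim2^{m_i/(d-1)}$, and \eqref{E6.1.2} gives the lower bound
for $s$.
\end{proof}

\end{document}
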